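\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant}\renewcommand\le{\leqslant}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cM{\mathcal M}
\def\Pic{\operatorname{Pic}}\def\Tr{\operatorname{Tr}}
\def\Res{\operatorname{Res}}\def\ord{\operatorname{ord}}
\def\d{\mathrm d}\def\vf{\varphi}

\begin{document}

\title{Genus estimates for curves in abelian varieties: the sharp Castelnuovo bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The problem of bounding the genus of a curve of degree $d$ that generates a
polarized abelian variety of dimension $g$ has been studied by Debarre and by
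Pareschi and Popa. Their estimates have leading terms $2d^2/(g-1)$ and
$d^2/(2g)$, and are known not to be optimal for $g\ge3$.

In this paper we determine the maximal geometric genus for all $g\ge2$ and
$d\ge2g$. Its leading term is $d^2/(4(g-1))$. The proof rests on a lower bound
for the second differences of the Hilbert function of the curve, obtained by
expanding the residue theorem along a theta section to second order.
\end{abstract}
\maketitle

\section{Introduction}

Consider a complex abelian variety $A$ of dimension $g\ge2$, an ample line bundle
$L$ on $A$, and a reduced irreducible curve $C\subset A$. We write $d=L\cdot C$
for the degree of $C$ and $\gamma$ for the genus of its normalization. We always
assume that $C$ \emph{generates} $A$, meaning that it lies in no translate of a
proper abelian subvariety. In this case $d\ge g$.

The Castelnuovo problem for abelian varieties is the following:
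\emph{given $d$ and $g$, what is the largest possible value of $\gamma$?}

\subsection{Historical sketch}

In projective space, Castelnuovo answered the corresponding question by counting
the conditions that a general hyperplane section of the curve imposes on forms of
each degree (see \cite[Chapter III]{ACGH}).

In Brill--Noether theory, Abramovich and Harris \cite{AH} and Debarre and Fahlaoui
\cite{DF} adapted this count to linear series moving in an abelian subvariety of a
Jacobian. Debarre \cite{Deb} used their ideas to obtain the first general estimate
for our problem. Pareschi and Popa \cite{PP} later developed a Castelnuovo theory on
principally polarized abelian varieties, with translates of the theta divisor in
place of hyperplanes.

Under additional hypotheses more is known. Welters \cite{Wel} proved that a curve
of twice the minimal class has $\gamma\le2g+1$. Macr\`\i{} and Schmidt \cite{MS}
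treated principally polarized threefolds of Picard rank one, and Alvarado
\cite{Alv} obtained a linear bound for smooth hyperelliptic curves. Further
estimates, involving the dimensions of certain linear series on the curve, are due
to Lombardi and Niu \cite{LN}.

\subsection{The estimates of Debarre and of Pareschi and Popa}

We recall the two estimates which, to our knowledge, are the best available in
terms of $d$ and $g$ alone. The first holds for every polarization.

\begin{Thm*}[{\cite[Theorem 5.1, Proposition 5.3]{Deb}}]
We have $\gamma<(2d-1)^2/(2(g-1))$. If $d<2g$ then $\gamma\le d$, and if $d=2g$
then $\gamma<3g$.
\end{Thm*}

The second has a better leading term, under a restriction on the polarization.

\begin{Thm*}[{\cite[Theorem B]{PP}}]
Suppose that $L$ is an indecomposable principal polarization, and write
$d-1=mg+\epsilon$ with $0\le\epsilon<g$. Then
$\gamma\le\binom{m+1}2g+(m+1)\epsilon+1$. The inequality is strict if $g\ge3$ and
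$d\ge g+2$.
\end{Thm*}

This bound is optimal for surfaces. Pareschi and Popa point out that it can be
improved in every higher dimension.

\subsection{Overview of this paper}

Define
\begin{equation}\label{eq:pi}
 \pi(d,g)=1+\sum_{k\ge0}\max\{0,\ d-1-2k(g-1)\}.
\end{equation}
Explicitly, for $d\ge2$,
\begin{equation}\label{eq:pi2}
 \pi(d,g)=1+a\bigl(d-1-(a-1)(g-1)\bigr),\qquad
 a=1+\Bigl\lfloor\frac{d-2}{2g-2}\Bigr\rfloor .
\end{equation}
Our main result is the following.

\begin{Thm}\label{thm:main}
Let $C$ be a reduced irreducible curve of degree $d$ generating a complex polarized
abelian variety of dimension $g\ge2$. Then its geometric genus satisfies
\[
 \gamma\le\pi(d,g)\le1+\frac{(d+g-2)^2}{4(g-1)} .
\]
For every $g\ge2$ and $d\ge2g$, the value $\pi(d,g)$ is attained by a smooth curve
generating a principally polarized abelian variety of dimension $g$.
\end{Thm}

For $d<2g$ we have $\pi(d,g)=d$. This is Debarre's bound, and we use it in the
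proof. In the next range we obtain an extension of Welters' inequality to arbitrary
curve classes and polarizations.

\begin{Cor}
If $2g\le d\le4g-3$ then $\gamma\le2d-2g+1$. In particular, every generating curve
of degree $2g$ has $\gamma\le2g+1$.
\end{Cor}

Following Castelnuovo and \cite{AH,PP}, we study the number of sections of general
twists of $kL$ on the normalization of $C$. The bound of Pareschi and Popa
corresponds to second differences in $k$ that are at least $g$. We show, after some
reductions, that they are at least $2g-2$ as long as the series remain special
(Theorem~\ref{thm:key}).

To gain the extra $g-2$, we restrict a series and its residual to a general theta
section and examine the fibers of the multiplication map. The second-order term of
the residue theorem gives a differential identity on each fiber. Its poles show
that a fiber of dimension $k\ge2$ forces $k-1$ new linear relations among the
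products.

The argument requires the monodromy of a general theta section, whose study was
proposed in \cite[Problem 6.2]{PP}. We show that it is the full symmetric group,
unless the curve is the image of another one under multiplication by an integer
$m\ge2$ (Proposition~\ref{prop:mon}).

\subsection{Contents of the paper}

In \S\ref{sec:prelim} we introduce theta sections and systems of divisors, and state
the estimate for second differences. In \S\ref{sec:mon} we compute the monodromy.
The estimate is proved for one theta divisor in \S\ref{sec:one} and for sums of
systems in \S\ref{sec:sums}. In \S\ref{sec:genus} we deduce Theorem~\ref{thm:main}.
Appendix~\ref{app:torus} contains a dimension formula for products of subvarieties
of a torus, and Appendix~\ref{app:not} collects the notation.

\section{General preliminaries}\label{sec:prelim}

In this section we set up the objects used in the proof. Throughout, $X$ is a smooth
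connected projective curve of genus $\gamma$ with canonical bundle $K$. Line bundles
are written additively. For standard facts on abelian varieties we refer to
\cite{BL}.

\subsection{Theta sections}\label{sec:theta}

Let $(A,\Theta)$ be an indecomposable principally polarized abelian variety of
dimension $n\ge2$. Let $V$ be its Lie algebra and $\theta$ the Riemann theta function
on $V$. The divisor $\Theta$ is irreducible and is preserved by no nonzero
translation. Its Gauss map to $\P(V^*)$ is dominant and generically finite. By Ein
and Lazarsfeld \cite{EL}, $\Theta$ is normal with rational singularities. We identify
$A$ with $\Pic^0A$ by $x\mapsto P_x$, where $P_x$ is the line bundle of which
$\theta(\cdot+u+x)/\theta(\cdot+u)$ is a meromorphic section for every $u$.

Let $f:X\to A$ be a morphism whose image generates $A$, and factor it as
\[
 X\xrightarrow{\ \vf\ }Y\xrightarrow{\ \iota\ }A,
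\]
where $Y$ is the normalization of $f(X)$. Put $e=\deg\iota^*\Theta$. We call $f$
\emph{indivisible} if it is not of the form $mf'$ with $m\ge2$ and $f':X\to A$.

The \emph{theta sections} are the divisors $\Gamma_u=f^*(\Theta-u)$. For general $u$
the divisor $\Gamma_u$ is reduced, and is the preimage of a set
$\bar\Gamma_u\subset Y$ of $e$ points. Its points $p$ depend locally holomorphically
on $u$. We let $G$ denote the monodromy group of this family. For $p\in\Gamma_u$ let
$\alpha_p\in V^*$ be the differential of $\theta$ at a lift of $f(p)+u$, and let
$\partial_vp$ be the derivative of $p$ as $u$ moves in the direction $v\in V$. Then
\begin{equation}\label{eq:dp}
 \partial_vp=-\alpha_p(v)/\alpha_p(f'(p))
\end{equation}
in any local coordinate at $p$.

\begin{Lem}\label{lem:basic}
For general $u$ the following hold.
\begin{enumerate}
\item $G$ is transitive, and for $p\in\Gamma_u$ the pair $(p,f(p)+u)$ is a general
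point of $X\times\Theta$.
\item If $p,q\in\Gamma_u$ and $\vf(p)\ne\vf(q)$, then $(p,q)$ is a general point of
$X\times X$.
\item The forms $\alpha_p$, $p\in\Gamma_u$, span $V^*$.
\end{enumerate}
\end{Lem}
\begin{proof}
The variety $\{(p,u):f(p)+u\in\Theta\}$ is isomorphic to $X\times\Theta$, and hence
irreducible. This gives (1).

If (2) fails, then $q$ is confined to a finite set once $p$ is fixed. By (1), for
general $p$ some such $q$ satisfies $\Theta-f(p)\subset\Theta-f(q)$. Thus
$f(p)=f(q)$, and since $p$ is general, $\vf(p)=\vf(q)$.

Finally, $u\mapsto[\Gamma_u]\in\Pic X$ is a translate of $u\mapsto f^*P_u$. It has
injective differential because $f(X)$ generates $A$. So no $v\ne0$ has
$\partial_vp=0$ for all $p$, and (3) follows from \eqref{eq:dp}.
\end{proof}

We will often take $u$ \emph{very general}. We do so in order that, for a given
countable list of algebraic conditions on the labelled points of $\Gamma_u$, each
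condition that holds at $u$ holds for general values of the parameter. By analytic
continuation it then still holds after the labels are permuted by $G$.

\subsection{Systems of divisors}

Decomposable polarizations and factors of small degree will be handled together by
means of the following notion.

\begin{Def}
A \emph{system} on $X$ consists of a nonconstant map $\vf:X\to Y$ to a smooth curve
of positive genus, a family of effective divisors called its \emph{members}, a
subgroup $T\subset\Pic^0X$ and a \emph{weight} $n$, of one of two kinds.
\begin{enumerate}
\item A \emph{point system}: the members are the fibers $\vf^*(t)$, the group is
$T=\vf^*\Pic^0Y$, and $n=1$. We put $e=1$.
\item A \emph{theta system}: $f=\iota\vf$ is as in \S\ref{sec:theta}, with $f$
indivisible and $e\ge2n$. The members are the theta sections, the group is
$T=f^*\Pic^0A$, and $n=\dim A$.
\end{enumerate}
\end{Def}

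In both cases the members are pullbacks of divisors of degree $e$ on $Y$, any two
of them differ by an element of $T$, and a general member avoids any given finite
set.

Fix finitely many systems $(\vf_i,Y_i,T_i,n_i,e_i)$, $i\in I$, with repetitions
allowed, and from now on put $T=\sum T_i$. Let $D_i$ be a member of the $i$-th
system. For nonempty $S\subset I$ let $\vf_S:X\to Y_S$ be the map to the normalization
of the image of $X$ in $\prod_{i\in S}Y_i$, and put
\[
 D_S=\sum_{i\in S}D_i,\qquad n_S=\sum_{i\in S}n_i .
\]
Then $D_S$ is the pullback of a divisor on $Y_S$ whose degree $e_S$ satisfies
\begin{equation}\label{eq:eS}
 e_S\ge\sum_{i\in S}e_i\ge n_S .
\end{equation}

\subsection{Second differences}

For a line bundle $N$ and an effective divisor $Z$ put
\[
 \ell(N)=\min_{\tau\in T}h^0(N+\tau),\qquad r_Z(N)=\ell(N)-\ell(N-Z).
\]
Thus $r_Z(N)$ is the dimension of the restriction $H^0(N+\tau)|_Z$ for general
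$\tau\in T$. Multiplying by a member disjoint from $Z$ gives
\begin{equation}\label{eq:mono}
 r_Z(N-D_i)\le r_Z(N).
\end{equation}
The Riemann--Roch formula reads $\ell(N)-\ell(K-N)=\deg N+1-\gamma$. We call $N$
\emph{special} if $\ell(N)$ and $\ell(K-N)$ are both positive. Define
\begin{align}
 \delta_S(N)&=\ell(N+D_S)-2\ell(N)+\ell(N-D_S)\notag\\
 &=\deg D_S-r_{D_S}(N)-r_{D_S}(K-N).\label{eq:delta}
\end{align}
This number does not depend on the choice of members, and it is nonnegative by
\eqref{eq:mono}. Our main estimate is the following.

\begin{Thm}\label{thm:key}
Suppose that $\vf_I$ has degree one. Then $\delta_I(N)\ge2n_I-2$ for every special
line bundle $N$.
\end{Thm}

The proof is organized by the traces of the holomorphic forms $ss'$, where
$s\in H^0(N+\tau)$ and $s'\in H^0(K-N-\tau)$.

\begin{Def}
A nonempty set $S\subset I$ is \emph{active} for $N$ if, for general $\tau\in T$,
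there are $s,s'$ as above with $\Tr_{\vf_S}(ss')\ne0$. Otherwise it is
\emph{inactive}.
\end{Def}

The sections form vector bundles over a dense open subset of $T$. So if $S$ is
inactive, all these traces vanish for general $\tau$. Activity is unchanged when $N$
is replaced by $K-N$, and a set containing an active set is active. Under the
hypotheses of Theorem~\ref{thm:key} the set $I$ is active.

A single point system is always inactive. Indeed, for general $\tau$ every $s$
deforms along $T$, so $ss'$ annihilates the tangent space of $T$ in $H^1(\cO_X)$
\cite[Chapter IV, \S4]{ACGH}. This space contains $\vf^*H^1(\cO_Y)$, and therefore
$\Tr_\vf(ss')=0$ by Serre duality.

\section{The monodromy of a theta section}\label{sec:mon}

In this section we keep the notation of \S\ref{sec:theta}. As in the projective case
\cite{Har}, the full symmetric group is obtained by combining a transitivity
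property with a simple tangency. We use the following theorem of Schreieder
\cite{Sch}: if $\Theta=C+W$ for a curve $C$ and a subvariety $W$ of codimension two,
then $A$ is a Jacobian and $C$ is an Abel--Jacobi curve. In particular
$\Theta\cdot C=n$.

\begin{Prop}\label{prop:mon}
Suppose that $f$ is indivisible and $e>n$.
\begin{enumerate}
\item If a $G$-invariant equivalence relation on $\Gamma_u$ has at least two classes,
then every class lies in a fiber of $\vf$.
\item $G$ acts on $\bar\Gamma_u$ as the full symmetric group.
\end{enumerate}
\end{Prop}

In the excluded case $e=n$ the curve $Y$ is an Abel--Jacobi curve, by the
Matsusaka--Ran criterion, and (2) follows from Jacobi inversion.

\begin{proof}
(1) Let there be $m\ge2$ classes. Sending $(p,u)$ to the class of $p$, regarded as a
divisor, defines a rational map from $X\times\Theta$ to $\Pic X$. Since $\Theta$ has
rational singularities, the Lefschetz theorem shows that the Albanese variety of a
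resolution of $\Theta$ is $A$. Our map is therefore the sum of a morphism on $X$ and
a homomorphism $\psi:A\to\Pic^0X$ evaluated at $f(p)+u$. We may rewrite it as
\[
 [\text{class of }p]=\chi(p)+\psi(u),\qquad \chi:X\to\Pic X .
\]
In particular $\chi$ is constant on every class.

If $\chi$ is a constant map, summing over the classes gives
$[\Gamma_u]=m\psi(u)+\text{const}$. So $f^*:\Pic^0A\to\Pic^0X$ is divisible by $m$.
By duality the homomorphism $\operatorname{Alb}X\to A$ is divisible by $m$, and hence
so is $f$, contrary to the hypothesis. Thus $\chi$ has finite fibers. By
Lemma~\ref{lem:basic}(2), equivalent points then have the same image in $Y$.

(2) By (1) the action on $\bar\Gamma_u$ is primitive, so it suffices to find a
transposition. This action is the monodromy of
\[
 \Psi:Y\times\Theta\to A,\qquad \Psi(t,z)=z-\iota(t).
\]
For smooth $z\in\Theta$, the map $\Psi$ is ramified at $(t,z)$ exactly when
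$\iota'(t)\in T_z\Theta$. In that case the image of $\d\Psi$ is $T_z\Theta$.

Let $\xi$ vary near a general point of $\P(V^*)$. Let $z_j(\xi)$ be the smooth points
of $\Theta$ with tangent hyperplane $\ker\xi$. Let $t_i(\xi)$ be the zeros of
$\iota^*\xi$ other than the zeros of $\d\iota$. Since $\iota(Y)$ generates $A$, there
is at least one $t_i$. By Bertini's theorem the $t_i$ are nonconstant and are simple
zeros.

The germs of maps $\xi\mapsto A$, taken modulo constants, form a vector space. The
$z_j$ have distinct classes in it, because no nonzero translation preserves $\Theta$.
The $\iota(t_i)$ have nonzero classes. Choose a real linear functional that takes
distinct values on the $z_j$ and is positive on some $-\iota(t_i)$. Number the germs
so that it is maximal on $z_1$ among the $z_j$, and on $-\iota(t_1)$ among the
$-\iota(t_i)$. Put $u(\xi)=z_1(\xi)-\iota(t_1(\xi))$. Comparing values of the
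functional gives:
\begin{itemize}
\item[$(*)$] if $u=z_j-\iota(t)$ identically, where $t$ is one of the $t_i$ or a
constant, then $j=1$ and $t=t_1$.
\end{itemize}

Let $R\subset Y\times\Theta$ be the irreducible component of the ramification divisor
that contains the points $(t_1(\xi),z_1(\xi))$. It dominates $\Theta$. Let $E$ be its
image in $A$. If $R\to E$ had fibers of positive dimension, we would get
$\Theta=\iota(Y)+E$ with $\dim E=n-2$. Schreieder's theorem would then give $e=n$.
So $E$ is a divisor, and its tangent hyperplane at $u(\xi)$ is $\ker\xi$ for general
$\xi$.

Over a general point $u(\xi)$ of $E$ the fiber of $\Psi$ is finite. It avoids
$Y\times\operatorname{Sing}\Theta$, which has dimension at most $n-2$. Any
ramification point $(t,z)$ in this fiber lies on a divisor dominating $E$, so
$T_z\Theta=T_{u(\xi)}E=\ker\xi$. Hence $z$ is one of the $z_j(\xi)$, and $t$ is one of
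the $t_i(\xi)$ or a zero of $\d\iota$. By $(*)$ the only ramification point is
$(t_1(\xi),z_1(\xi))$.

The Jacobian of $\Psi$ is $\d\theta_z(\iota'(t))$. It vanishes to first order along
$R$, because $t_1$ is a simple zero of $\iota^*\xi$. The ramification index is
therefore two, and a small loop around $E$ acts as a transposition.
\end{proof}

\section{An estimate for a single theta system}\label{sec:one}

In this section we prove the following case of our estimate. Note that $\vf$ may have
any degree.

\begin{Prop}\label{prop:one}
If the $i$-th system is a theta system of weight $n$ and $\{i\}$ is active for $N$,
then $\delta_{\{i\}}(N)\ge2n-2$.
\end{Prop}

We drop the index $i$. Replacing $N$ by $N+\tau$ for a general $\tau\in T$, we may
compute $\delta(N)$ and test activity using only the twists
\[
 N_y=N+f^*P_y,\qquad N'_z=K-N+f^*P_z .
\]
Let $\Omega\subset H^0(K)$ be the span of the products $ss'$ with $s\in H^0(N_y)$,
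$s'\in H^0(N'_{-y})$ and $y$ general. By hypothesis $\Tr_\vf\Omega\ne0$. Fix a very
general $u$ and write $\Gamma=\Gamma_u$.

\subsection{The residue relation}

For $y\in V$ we regard sections of $N_y$ as quasi-periodic sections of $N$ on
$X\times_AV$, with the multiplier of $\theta(\cdot+y)/\theta(\cdot)$, and similarly
for $N'_z$. Choose a lift of each $p\in\Gamma$, in such a way that points in one fiber
of $\vf$ have the same image in $V$. Trivialize $N$ at the points of $\Gamma$. For
$s\in H^0(N_y)$, $s'\in H^0(N'_z)$ and $x\in V$ put
\[
 b_p=s(p),\qquad b'_p=\Res_p\frac{s'}{\theta(f+u)},\qquad a_p(x)=\theta(f(p)+u+x).
\]
If $x+y+z=0$ then $ss'\,\theta(f+u+x)/\theta(f+u)$ is a meromorphic form on $X$ with
poles only on $\Gamma$. The residue theorem gives
\begin{equation}\label{eq:R}
 \sum_{p\in\Gamma}a_p(x)\,b_p\,b'_p=0\qquad(x+y+z=0).
\end{equation}

Let $M_y$ and $M'_z$ be the subspaces of $\C^\Gamma$ formed by the vectors $b$ and
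$b'$. Let $r$ and $r'$ be their dimensions for general $y,z$. By \eqref{eq:delta},
\begin{equation}\label{eq:dr}
 \delta(N)=|\Gamma|-r-r'.
\end{equation}
The points of $\Gamma$ are general, so no coordinate vanishes identically on $M_y$ or
$M'_z$. Intrinsically, $b_p$ lies in the fiber of $P_y$ at $f(p)$, which is also the
fiber of $P_{f(p)}$ at $y$. The same applies to $b'_p$.

We multiply vectors in $\C^\Gamma$ coordinatewise. When $z=-y$, the vector $w=bb'$
consists of the residues of $\omega/\theta(f+u)$, where $\omega=ss'$. By
\eqref{eq:dp},
\begin{equation}\label{eq:abel}
 w_p\,\alpha_p(v)=-\omega(\partial_vp).
\end{equation}
Let $U\subset\C^\Gamma$ be the span of these vectors $w$, that is, the image of
$\Omega$. Since $\Tr_\vf\Omega\ne0$ and the points of $\bar\Gamma_u$ are general,
\begin{equation}\label{eq:active}
 \text{for each }t\in\bar\Gamma_u,\quad
 \sum_{\vf(p)=t}w_p\ \text{ is not identically zero on }U.
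\end{equation}

Write $a_p(x)=\alpha_p(x)+Q_p(x)+O(|x|^3)$ with $Q_p$ quadratic. Fix $y$ and $b$,
extend $b'$ to a local section of $z\mapsto M'_z$, and differentiate \eqref{eq:R} at
$x=0$. We obtain
\begin{equation}\label{eq:R1}
 \sum_pw_p\,\alpha_p(v)=0\qquad(w\in U,\ v\in V).
\end{equation}
Thus $U^\perp$ contains $\alpha(V)$, where $\alpha(v)=(\alpha_p(v))_p$. By
Lemma~\ref{lem:basic}(3) the map $\alpha:V\to\C^\Gamma$ is injective.

\subsection{The fibers of the multiplication map}

Let $\cM$ be the variety of triples $(y,b,b')$, where $y$ lies in a sufficiently small
dense open subset of $A$, and $b\in M_y$, $b'\in M'_{-y}$ have all coordinates
nonzero. We take these triples modulo $(b,b')\sim(cb,c^{-1}b')$ for $c\in\C^*$. Then
$\cM$ is irreducible of dimension $n+r+r'-1$, and we have a morphism
\[
 \mu:\cM\to U,\qquad \mu(y,b,b')=bb'.
\]
Let $F$ be an irreducible component of the fiber over a very general point $w$ of the
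image, and put $k=\dim F$. Clearly
\begin{equation}\label{eq:lower}
 \dim U\ge n+r+r'-1-k.
\end{equation}

\begin{Lem}\label{lem:finite}
The projection $y:F\to A$ is generically finite onto its image.
\end{Lem}
\begin{proof}
Put $\T=(\C^*)^\Gamma$. Let $W_{y,z}$ be the closure in $\T$ of the product of
$M_y\cap\T$ and $M'_z\cap\T$. It is enough to show that $\dim W_{y,-y}=r+r'-1$ for
very general $y$. Suppose that the dimension is smaller.

Let $H$ be the identity component of the stabilizer of $W_{y,-y}$. By
Lemma~\ref{lem:torus}, $\dim W_{y,-y}$ is the sum of $\dim H$ and the dimensions of
the images of $M_y\cap\T$ and $M'_{-y}\cap\T$ in $\T/H$. There are only countably many
subtori, so these last two dimensions take their generic values. The same sum
therefore bounds $\dim W_{y,z}$ from above for general independent $y$ and $z$, and we
get $\dim W_{y,z}<r+r'-1$. By Lemma~\ref{lem:torus} again, the stabilizer of
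$W_{y,z}$ contains a subtorus strictly larger than the scalars.

Let $H'$ be generated by the cocharacters that stabilize $W_{y,z}$ for general
$(y,z)$. By countability, $H'$ is strictly larger than the scalars. Since $u$ is very
general, $H'$ is $G$-invariant. Call $p$ and $q$ equivalent if the $p$-th and $q$-th
coordinates agree on $H'$. This relation is $G$-invariant and has at least two
classes. By Proposition~\ref{prop:mon}(1), each class lies in a fiber of $\vf$.

Now \eqref{eq:R} holds on all of $W_{y,z}$, and distinct characters of $H'$ are
linearly independent. So \eqref{eq:R} holds separately on each class, and hence on
each fiber of $\vf$. On such a fiber $a_p(x)$ is independent of $p$, and it is nonzero
for general $x$. Consequently $\sum_{\vf(p)=t}b_pb'_p=0$ for general $(y,z)$. Letting
$z\to-y$ contradicts \eqref{eq:active}.
\end{proof}

The next lemma is the only place where the second-order term of \eqref{eq:R} is used.

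\begin{Lem}\label{lem:pole}
Suppose that $k\ge2$. Then there are a nonconstant vector $\beta\in\Z^\Gamma$ and an
abelian subvariety of $A$ with Lie algebra $V'$, such that $\dim V'\ge k-1$ and
$\beta\,\alpha(V')\subset U^\perp$.
\end{Lem}
\begin{proof}
Let $(y(t),b(t),b'(t))$ be a holomorphic arc in $F$. Applying \eqref{eq:R} to $b(0)$
and $b'(t)$ gives
\[
 \sum_pa_p\bigl(y(t)-y(0)\bigr)\,b_p(0)\,b'_p(t)=0 .
\]
Take the coefficient of $t^2$. The term involving $y''(0)$ vanishes by \eqref{eq:R1}.
Fix $q\in\Gamma$. By \eqref{eq:R1} we may also replace $\d\log b'_p$ by
$\d\log(b'_p/b'_q)$. The result is an identity of symmetric $2$-forms on $F$:
\begin{equation}\label{eq:R2}
 \sum_pw_p\;y^*\alpha_p\cdot\d\log(b'_p/b'_q)=-\sum_pw_p\;y^*Q_p .
\end{equation}
Here the $w_p$ are constants, and $\alpha_p$ and $Q_p$ are regarded as invariant forms
on $A$. The left side is computed using local lifts of $y$ to $V$.

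Let $\bar F$ be a smooth projective model of $F$ on which $y$ is a morphism. Choose
$p_0\in\Gamma$ with $\vf(p_0)\ne\vf(q)$. Then $b'_{p_0}/b'_q$ is a nonzero rational
section of $y^*P_{f(q)-f(p_0)}$. By Lemma~\ref{lem:basic}(2), and because $f(X)$
generates $A$, the point $f(q)-f(p_0)$ lies in none of the countably many proper
closed subgroups of $A$. The kernel of $y^*:\Pic^0A\to\Pic^0\bar F$ is such a
subgroup. So the divisor of $b'_{p_0}/b'_q$ is nonzero, although it is numerically
trivial.

By Lemma~\ref{lem:finite}, the Stein factorization of $y$ gives a birational morphism
from $\bar F$ to a normal variety. The negativity lemma says that a numerically
trivial divisor exceptional for such a morphism is zero. Hence the divisor of
$b'_{p_0}/b'_q$ has a component $B$ with $\dim y(B)=k-1$. Put
$\beta_p=\ord_B(b'_p/b'_q)$. Then $\beta_q=0\ne\beta_{p_0}$.

Let $\nu$ be a local equation of $B$ at a general point, and put
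$\rho=\sum_p\beta_pw_p\alpha_p\in V^*$. The right side of \eqref{eq:R2} is regular on
$\bar F$. It follows that $y^*\rho\cdot\d\nu/\nu$ is regular, so $y^*\rho\cdot\d\nu$
vanishes at the points of $B$. Since $\d\nu\ne0$, so does $y^*\rho$. Thus $\rho$
annihilates the general tangent spaces of $y(B)$. These span the Lie algebra $V'$ of
the abelian subvariety generated by $y(B)$. We conclude that $\dim V'\ge k-1$ and that
$w$ is orthogonal to $\beta\,\alpha(V')$.

There are countably many pairs $(\beta,V')$, and $w$ is very general in the
irreducible image of $\mu$. So the whole image, and hence $U$, is orthogonal to
$\beta\,\alpha(V')$.
\end{proof}

\subsection{Counting the relations}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
We claim that
\begin{equation}\label{eq:upper}
 \dim U^\perp\ge n+k-1 .
\end{equation}
Together with \eqref{eq:lower} this gives $|\Gamma|\ge2n-2+r+r'$, which is the
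assertion by \eqref{eq:dr}.

For $k\le1$ the claim follows from \eqref{eq:R1}. Let $k\ge2$, and take $V'$ as in
Lemma~\ref{lem:pole}. Let $\mathcal B\subset\C^\Gamma$ be the span of all
$\beta\in\Z^\Gamma$ with $\beta\,\alpha(V')\subset U^\perp$. By \eqref{eq:abel} this
condition says that
\[
 \sum_p\beta_p\,\omega(\partial_vp)=0\qquad(\omega\in\Omega,\ v\in V').
\]
As $\Omega$ does not depend on $u$, and $u$ is very general, $\mathcal B$ is
$G$-invariant. It contains the constants and a nonconstant vector.

Suppose first that all elements of $\mathcal B$ are constant on the fibers of $\vf$.
By Proposition~\ref{prop:mon}(2), $\mathcal B$ then contains the indicator function of
every fiber. For a fixed nonzero $v\in V'$ we have $\alpha_p(v)\ne0$, since $f(p)+u$ is
a general point of $\Theta$. Moreover $\alpha_p(v)$ is constant along each fiber. So
the sums over the fibers vanish on $U$, contrary to \eqref{eq:active}.

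Thus some element of $\mathcal B$ is nonconstant on some fiber. Since $G$ is
transitive, a general $\beta\in\mathcal B$ is nonconstant on every fiber. If
$\beta\,\alpha(v)$ is constant on the fibers, then $\alpha(v)=0$ and so $v=0$. All
elements of $\alpha(V)$ are constant on the fibers. Therefore $U^\perp$ contains the
direct sum $\alpha(V)\oplus\beta\,\alpha(V')$, of dimension $n+\dim V'$. This proves
\eqref{eq:upper}.
\end{proof}

\section{Sums of systems}\label{sec:sums}

In this section we prove Theorem~\ref{thm:key} by adding systems to one another. The
main tool describes the case of equality in \eqref{eq:mono}.

\subsection{A splitting lemma}

Let $Z\subset X$ be finite. We say that a subspace of $\C^Z$ \emph{splits along} a map
defined on $X$ if it is stable under multiplication by the indicator functions of the
fibers of that map.

\begin{Lem}\label{lem:split}
Let $j\in I$, and let $Z$ be a reduced divisor. If the $j$-th system is a theta system,
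assume that $Z$ avoids the finitely many points over which $\iota_j$ is not injective.
If $r_Z(N-D_j)=r_Z(N)$, then $H^0(N+\tau)|_Z$ splits along $\vf_j$ for general
$\tau\in T$.
\end{Lem}
\begin{proof}
Put $M(\tau)=H^0(N+\tau)|_Z$. Let $E,E'$ be members of the $j$-th system disjoint from
$Z$, with canonical sections $1_E,1_{E'}$. For general $\tau$ the hypothesis gives
\[
 M(\tau)=1_E\cdot H^0(N+\tau-E)|_Z,\qquad
 M(\tau+E'-E)=1_{E'}\cdot H^0(N+\tau-E)|_Z .
\]
So multiplication by $1_{E'}/1_E$ maps $M(\tau)$ onto $M(\tau+E'-E)$. Composing such
maps, we see that for general $\tau$ the space $M(\tau)$ is stable under any given
rational function whose divisor is a sum of differences $E'-E$ of this kind.

It remains to check that these functions separate points of $Z$ in different fibers
of $\vf_j$. For a point system they include all rational functions on $Y_j$ that are
units on $\vf_j(Z)$. For a theta system they include the pullbacks of
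\[
 \zeta\mapsto\frac{\theta(\zeta+a)\,\theta(\zeta+c-a)}{\theta(\zeta+b)\,\theta(\zeta+c-b)}
\]
for general $a,b,c$. Such a function separates two given points $\zeta_1\ne\zeta_2$, as
one sees by specializing $a$ so that $\theta(\zeta_1+a)=0\ne\theta(\zeta_2+a)$.
\end{proof}

\subsection{Two addition formulas}

Fix a special line bundle $N$, and write $\delta_S=\delta_S(N)$.

\begin{Lem}\label{lem:inactive}
Let $S,J\subset I$ be disjoint and nonempty. If $J$ is inactive and $S\cup J$ is
active, then $\delta_{S\cup J}\ge\delta_S+2e_J$.
\end{Lem}
\begin{proof}
Let $Z$ be a general fiber of $\vf_J$, and put $m=|Z|$. For a line bundle $N_1$ and
general $\tau$, the global sections of $N_1+\tau$ generate a subsheaf of
$\vf_{J*}(N_1+\tau)$ of rank $r_Z(N_1)$. Since $D_J$ is the pullback of a divisor of
degree $e_J$,
\begin{equation}\label{eq:rank}
 r_{D_J}(N_1)\le e_J\,r_Z(N_1).
\end{equation}

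As $J$ is inactive, $H^0(N+\tau)|_Z$ and $H^0(K-N-\tau)|_Z$ are orthogonal for the
nondegenerate pairing given by the trace. Hence
\begin{equation}\label{eq:orth}
 r_Z(N)+r_Z(K-N)\le m .
\end{equation}

We claim that $r_Z(N-D_S)\le r_Z(N)-1$. Otherwise \eqref{eq:mono} gives
$r_Z(N-D_j)=r_Z(N)$ for every $j\in S$. By Lemma~\ref{lem:split}, $H^0(N+\tau)|_Z$ then
splits along every such $\vf_j$, and therefore along $\vf_{S\cup J}$. The orthogonality
now holds separately on each fiber of $\vf_{S\cup J}$ contained in $Z$. This makes
$S\cup J$ inactive, a contradiction. The same claim holds with $K-N$ in place of $N$.

Finally, by Riemann--Roch, \eqref{eq:rank}, the claim and \eqref{eq:orth},
\begin{align*}
 \delta_{S\cup J}-\delta_S
 &=me_J-r_{D_J}(K-N-D_S)-r_{D_J}(N-D_S)\\
 &\ge e_J\bigl(m-r_Z(K-N)-r_Z(N)+2\bigr)\ge2e_J.\qedhere
\end{align*}
\end{proof}

\begin{Lem}\label{lem:active}
Let $S\subset I$ be nonempty, and let $j\notin S$. If $\{j\}$ is active, then
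$\delta_{S\cup\{j\}}\ge\delta_S+\delta_{\{j\}}+2$.
\end{Lem}
\begin{proof}
The $j$-th system is a theta system. Let $Z$ be a very general member of it. By
Riemann--Roch,
\begin{multline*}
 \delta_{S\cup\{j\}}-\delta_S-\delta_{\{j\}}\\
 =\bigl(r_Z(N)-r_Z(N-D_S)\bigr)+\bigl(r_Z(K-N)-r_Z(K-N-D_S)\bigr).
\end{multline*}
Both terms are nonnegative. By symmetry it is enough to show that the first is not
zero.

Suppose that it is zero, and pick $i\in S$. By \eqref{eq:mono} and
Lemma~\ref{lem:split}, $H^0(N+\tau)|_Z$ splits along $\vf_i$. By
Lemma~\ref{lem:basic}(2), two points of $Z$ in different fibers of $\vf_j$ lie in
different fibers of $\vf_i$. So $H^0(N+\tau)|_Z$ also splits along $\vf_j$. The relation
\eqref{eq:R1} then holds separately on each fiber of $\vf_j$. On such a fiber
$\alpha_p$ is a constant nonzero form, and we contradict \eqref{eq:active}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

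We first find an active set $S$ with $\delta_S\ge2n_S-2$ that contains every $i$ for
which $\{i\}$ is active.

If there are such indices, let $S$ be the set of all of them. They are theta systems,
and Proposition~\ref{prop:one} and Lemma~\ref{lem:active} give $\delta_S\ge2n_S-2$.

If there are none, let $S$ be a minimal active set. It exists because $I$ is active,
and it has at least two elements. Choose $j\in S$ of smallest weight, and put
$J=S\setminus\{j\}$. Then $J$ is inactive, and Lemma~\ref{lem:inactive} gives
\[
 \delta_S\ge\delta_{\{j\}}+2e_J\ge2e_J.
\]
If $n_j=1$, then $e_J\ge n_J=n_S-1$ by \eqref{eq:eS}. If $n_j\ge2$, then all systems in
$S$ are theta systems, so $e_J\ge2n_J\ge n_S$. In both cases $\delta_S\ge2n_S-2$.

Now add the remaining indices $i$ to $S$, one at a time. Each $\{i\}$ is inactive, so by
Lemma~\ref{lem:inactive} each step increases $\delta$ by at least $2e_i\ge2n_i$. We
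arrive at $\delta_I\ge2n_I-2$. \qed

\section{Genus estimates}\label{sec:genus}

In this section we prove Theorem~\ref{thm:main}. It is clear from \eqref{eq:pi} that
$\pi(d,g)$ is nondecreasing in $d$ and nonincreasing in $g$. The second inequality of
the theorem follows by maximizing the expression in \eqref{eq:pi2} over real $a$.

\subsection{Reduction to systems}

Let $X$ be the normalization of $C$. There is an isogeny $A\to A'$ such that $L$ is the
pullback of a principal polarization. Let $X'$ be the normalization of the image of
$C$. Then $X$ is a component of $X'\times_{A'}A$, so $X\to X'$ is \'etale, say of
degree $m$. The image of $C$ has degree $d/m$, and $\gamma-1=m(g(X')-1)$. Comparing
\eqref{eq:pi} term by term gives
\[
 m\bigl(\pi(d/m,g)-1\bigr)\le\pi(d,g)-1 .
\]
We may therefore assume that $L$ is principal.

Write $(A,L)=\prod(A_i,\Theta_i)$ with indecomposable factors, and let $f_i:X\to A_i$ be
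the projections. If $f_i=mf_i'$ with $m\ge2$, replace $f_i$ by $f_i'$. The map to $A$
remains birational onto a generating curve, and its degree decreases. So we may assume
that each $f_i$ is indivisible. Let $\vf_i:X\to Y_i$ be the map to the normalization of
$f_i(X)$. Put $n=\dim A_i$, and let $e$ be the degree of $\Theta_i$ on $Y_i$. We
associate systems with this factor as follows.
\begin{enumerate}
\item If $n=1$, take the point system of $\vf_i$.
\item If $n\ge2$ and $e\ge2n$, take the theta system of $f_i$.
\item If $n\ge2$ and $e<2n$, let $h$ be the genus of $Y_i$. Then $n\le h$, and $h\le e$
by Debarre's theorem. Take $h$ copies of the point system of $\vf_i$.
\end{enumerate}
For the resulting collection $I$, the map $\vf_I$ has degree one, and
\[
 d':=\deg D_I\le d,\qquad g':=n_I\ge g .
\]
Moreover, every class in $D_I+T$ is effective. In case (3) this holds because every
line bundle of degree $h$ on $Y_i$ has a nonzero section.

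\subsection{The upper bound}

Put $D=D_I$ and $c_k=\ell(kD)-\ell((k-1)D)$. Since $T$ has positive dimension,
$\ell(\cO_X)=0$ and $\ell(K)=\gamma-1$. We have just seen that $\ell(kD)\ge1$ for
$k\ge1$. In particular $c_1\ge1$.

Let $a\ge1$ be the least integer with $\ell(K-aD)=0$. For $1\le k<a$ the bundle $kD$ is
special, and Theorem~\ref{thm:key} gives
\[
 c_{k+1}-c_k=\delta_I(kD)\ge2g'-2 .
\]
Thus $c_k\ge1+2(k-1)(g'-1)$ for $1\le k\le a$. By Riemann--Roch,
\begin{multline*}
 \gamma-1=\sum_{k=1}^a\bigl(\ell(K-(k-1)D)-\ell(K-kD)\bigr)\\
 =\sum_{k=1}^a(d'-c_k)\le\pi(d',g')-1\le\pi(d,g)-1 .
\end{multline*}

\subsection{Curves of maximal genus}

Let $d\ge2g$, let $a$ be as in \eqref{eq:pi2}, and put $b=d-a(g-1)$. Then $a\ge2$. Since
$d-2\ge2(a-1)(g-1)$, also $b\ge2$.

Choose a smooth curve $Y$ of genus $g-1$ with a map of degree $b$ to $\P^1$, and an
elliptic curve $E$ with a map of degree $a$ to $\P^1$. Let $C\subset Y\times E$ be a
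general member of the pullback of $|\cO(1,1)|$. This system is ample and base point
free, so $C$ is smooth and connected. We regard $C$ as a curve in $A=J(Y)\times E$, with
the product principal polarization. The map
\[
 H^1(\cO_A)=H^1(\cO_{Y\times E})\to H^1(\cO_C)
\]
is injective by Kodaira vanishing, so $C$ generates $A$.

The projections of $C$ to $Y$ and $E$ have degrees $a$ and $b$. Hence $C$ has degree
$a(g-1)+b=d$. By adjunction $2\gamma-2=2ab+a(2g-4)$, that is,
\[
 \gamma=1+a(b+g-2)=\pi(d,g).
\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Concluding remarks and some open questions}

For $g<d<2g$ we do not claim that the value $\pi(d,g)=d$ is attained. The results of
\cite{Deb} show that this range is tied to the traces of totally positive algebraic
integers.

Our extremal curves lie in products. For indecomposable principal polarizations the
bound is still attained at $d=2g$, by Abel--Prym curves, but for $g\ge3$ and large $d$
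one expects a smaller maximum. For threefolds of Picard rank one this is confirmed by
\cite{MS}. On a generic principally polarized abelian variety, Debarre \cite{Deb}
conjectures that a curve of $c$ times the minimal class has $\gamma\le cg+(c-1)^2$.
Theorem~\ref{thm:main} does not settle this for $c\ge3$ and $g\ge3$.

Finally, we have bounded only the geometric genus. It is natural to ask whether
$\pi(d,g)$ also bounds the arithmetic genus of $C$.

\appendix

\section{A dimension formula for products in a torus}\label{app:torus}

The following algebraic form of Kneser's theorem is standard. Closely related formulas
appear in \cite{DRY} and, for linear spaces, in \cite{Ber}. We include the short proof.

\begin{Lem}\label{lem:torus}
Let $Z_1,Z_2$ be irreducible subvarieties of a complex torus $\T=(\C^*)^m$. Let $Z$ be
the closure of $Z_1Z_2$, and $H$ the identity component of its stabilizer. Then
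\[
 \dim Z=\dim(Z_1H/H)+\dim(Z_2H/H)+\dim H .
\]
\end{Lem}
\begin{proof}
Passing to $\T/H$, we may assume that the stabilizer is finite. We must show that
$Z_1\times Z_2\to Z$ is generically finite. We identify tangent spaces with subspaces of
the Lie algebra of $\T$ by translation.

Suppose that the fiber over a very general $w\in Z$ contains an irreducible curve
$t\mapsto(z_1(t),z_2(t))$. For each $t_0$, the curve $t\mapsto z_1(t)z_2(t_0)$ lies in $Z$
and passes through $w$ at $t=t_0$. Hence $\d\log z_1$ takes values in $T_wZ$. So do its
residues on the smooth completion of the curve. Since $z_1$ is nonconstant, one of these
residues is a nonzero cocharacter $\beta$.

There are countably many cocharacters, so a single $\beta\ne0$ is tangent to $Z$ at all
smooth points. The corresponding one-parameter subgroup then preserves $Z$, a
contradiction.
\end{proof}

\section{List of notations}\label{app:not}

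\begin{center}
\begin{tabular}{|c|p{0.55\textwidth}|c|}
\hline
Notation & Meaning & Introduced in\\ \hline
$\pi(d,g)$ & The genus bound & \eqref{eq:pi}\\
$\Gamma_u,\ \bar\Gamma_u$ & A theta section on $X$, and on $Y$ & \S\ref{sec:theta}\\
$G$ & The monodromy group of $\Gamma_u$ & \S\ref{sec:theta}\\
$\alpha_p$ & The differential of $\theta$ at $f(p)+u$ & \S\ref{sec:theta}\\
$D_S,\ n_S,\ e_S$ & Member, weight and degree on $Y_S$ of a sum of systems & \S\ref{sec:prelim}\\
$\ell(N),\ r_Z(N)$ & Generic number of sections, and of their restrictions to $Z$ & \S\ref{sec:prelim}\\
$\delta_S(N)$ & The second difference of $\ell$ & \eqref{eq:delta}\\
$M_y,\ M'_z$ & Restrictions of a series and its residual to $\Gamma$ & \S\ref{sec:one}\\
$U$ & The span of the products $M_yM'_{-y}$ & \S\ref{sec:one}\\
\hline
\end{tabular}
\end{center}

\end{document}
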